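\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\rz}{\mathbb R}
\newcommand{\cz}{\mathbb C}
\newcommand{\qz}{\mathbb Q}
\newcommand{\gz}{\mathbb Z}
\newcommand{\hz}{\mathbb H}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fv}{\mathfrak v}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\ph}{\varphi}
\newcommand{\eps}{\varepsilon}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{rem}[prop]{Remark}
\newtheorem{defi}[prop]{Definition}
\newcommand{\pf}{\noindent{\em Proof. }}
\newcommand{\qed}{\hfill$\diamond$\vspace{1.5ex}}

\title{Monotone symplectic manifolds that are not uniruled}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
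\maketitle

{\small\tableofcontents}
\vspace{1cm}

\addcontentsline{toc}{section}{Introduction}
\noindent{\Large\bf Introduction}
\vspace{1.5ex}

\noindent
The classification of projective manifolds rests on two theorems of Mori,
by which positivity of the first Chern class produces rational curves. A
Fano manifold is covered by rational curves, and a projective manifold
containing a curve $C$ with $c_1\cdot C>0$ contains a rational curve
\cite{mori1}, \cite{mori2}, \cite{kollar1}. Gromov's theory of pseudo
holomorphic curves \cite{gromov} and the Gromov-Witten (GW) invariants built
on it \cite{ruantian}, \cite{siebert} give these statements a meaning for any
closed symplectic manifold. Such a manifold is called {\em uniruled} if some
genus zero invariant with a point insertion, in a non-zero homology class,
does not vanish \cite{huliruan}. Koll\'ar and Ruan showed that a projective
manifold covered by rational curves is uniruled in this sense
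\cite{kollar2}, \cite{ruan}. The counterparts of Fano manifolds are the
{\em monotone} symplectic manifolds, by which we mean those with
$c_1=[\omega]$ in $H^2(\,\cdot\,;\rz)$.

Mori's proofs use reduction to positive characteristic, which has no
symplectic substitute. Whether every monotone symplectic manifold is
uniruled has therefore remained a basic question of symplectic birational
geometry; for this programme see \cite{huliruan}, \cite{liruan}, and for
recent work \cite{bpx}, \cite{cai}. The evidence has been on the positive
side. In dimension four $c_1\cdot[\omega]>0$ already forces a manifold to be
rational or ruled \cite{liu}, \cite{ohtaono}. Manifolds with a non-trivial
Hamiltonian circle action are uniruled \cite{mcduff}. Non-K\"ahler monotone
manifolds exist from dimension twelve on, as twistor spaces of hyperbolic
manifolds \cite{reznikov}, \cite{finepanov}, but Evans' computation of
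quantum cohomology shows the twelve-dimensional ones he treats to be uniruled
as well \cite{evans}.

In this paper we answer the question in the negative. We also show that the
second of Mori's theorems fails for symplectic manifolds, even if the curve
$C$ is detected by a GW-invariant.
\vspace{1ex}

\noindent{\em Outline of paper.}\\
Ampleness of the anticanonical bundle does not make a {\em non-compact}
complex manifold uniruled. Consider two copies of the spinor bundle over the
quadric threefold. The total space has $c_1=3-2=1$ on lines. It is birational
to an affine cone, so no compact curve passes through its general point. Our
smallest example is a closed manifold fibered by quadric threefolds, each
with this normal bundle. It is a twistor space $Z$ over a compact quotient of
the quaternionic hyperbolic plane. Chapter~\ref{ch_twistor} constructs a
class of such spaces and computes their first Chern class.

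For the homogeneous almost complex structure $J$ the fibers are holomorphic,
so $Z$ is covered by spheres. We have to remove these from an open set, in
all degrees at once. Convex functions on the symmetric space give exact
2-forms $\Theta$ on the universal cover of $Z$ that are non-negative on
$J$-complex lines (Chapter~\ref{ch_forms}). Such a form vanishes on the
fibers, but it has a mixed term pairing vertical with horizontal vectors.
Where this term is non-degenerate, a small tilt of $J$ makes $\Theta$
strictly positive. By Stokes' theorem no sphere can then enter.

The difficulty is that a non-constant convex function is never invariant
under the covering group, whereas the tilt has to be. We add to a Busemann
function an invariant function that is almost convex and very steep
somewhere. Such a function exists once the injectivity radius is large. At
the steep places it alone determines the direction of the tilt
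(Chapter~\ref{ch_tilt}). The argument is pointwise and needs no analysis of
moduli spaces. GW-invariants enter only in Chapter~\ref{ch_gw}.
\vspace{1ex}

The results are the following two theorems, proved in
Sections~\ref{sect_vanishing} and~\ref{sect_aspherical}.

\begin{theorem}\label{main}
There is a closed connected symplectic manifold $(Z,\omega)$ of dimension $14$
with $c_1(Z)=[\omega]$, together with an $\omega$-compatible almost complex
structure $J'$ and a non-empty open set $U\subset Z$, such that no
non-constant $J'$-holomorphic sphere meets $U$.

All genus zero GW-invariants of $Z$ in non-zero classes with a point
insertion vanish, descendants included. In particular $Z$ is not uniruled.

There are infinitely many symplectic deformation types of such manifolds in
dimension $14$, and in every even dimension at least $108$.
\end{theorem}

\begin{theorem}\label{second}
For every even $k\ge4$ there is a closed aspherical symplectic manifold
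$(Y,\omega)$ of dimension $2k+2$ with $c_1(Y)\cdot[\omega]^k>0$, and a class
$\beta\in H_2(Y;\gz)$ with $c_1(Y)\cdot\beta>0$ whose GW-invariant in some
genus $g\ge2$ is non-zero.
\end{theorem}

The manifolds in Theorem~\ref{main} have infinite fundamental group. We do
not know if there are simply connected examples, or examples of dimension
$6$ to $12$. Nor do we decide if a monotone manifold must have at least one
non-vanishing genus zero invariant in a non-zero class.

The spaces we use are not new. Symplectic twistor spaces are due to Reznikov
\cite{reznikov}, and Fine and Panov drew attention to the monotone ones
\cite{finepanov}. The first Chern class of general elliptic orbits has been
computed by Alekseevsky and Podest\`a \cite{alpo} and by Della Vedova and
Gatti \cite{dvga}. The second formula of Lemma~\ref{theta} expresses the fact
that holomorphic curves in twistor spaces project to harmonic maps
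\cite{eells}, \cite{burstall}. Tilting an almost complex structure by a closed
2-form, in order to confine curves, was used by Lee and Parker on K\"ahler
surfaces \cite{leeparker}. What we add is the non-degeneracy condition of
Definition~\ref{def_twistor}, the construction of an invariant tilt from a
form that is not invariant, and the observation that non-degeneracy is
compatible with monotonicity.


\section{Monotone twistor spaces}\label{ch_twistor}
This chapter introduces our manifolds and isolates two conditions on them.
One gives monotonicity. The other will rule out uniruledness.

\subsection{Definition}
Let $G$ be a connected, non-compact, simple linear Lie group, $K$ a maximal
compact subgroup, and $\fg=\fk\oplus\fp$ the Cartan decomposition. With $B$
the Killing form, let $\langle\,,\rangle$ be the scalar product equal to $-B$
on $\fk$ and to $B$ on $\fp$, the two summands being orthogonal. It makes
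$\tilde M=G/K$ a simply connected manifold of non-positive curvature. We
write $o\in\tilde M$ for the base point.

\begin{defi}\rm\label{def_twistor}
An element $\xi\in\fk$ is a {\em twistor element} if there is a decomposition
$\fk=\fv\oplus\fm$ with $\fm\ne0$ such that
\begin{itemize}
\item $\ad\xi=0$ on $\fv$, \ $(\ad\xi)^2=-4$ on $\fm$, \ and $(\ad\xi)^2=-1$
on $\fp$
\item $\fv=\rz\xi\oplus[\fv,\fv]$.
\end{itemize}
Put $\dim_\rz\fm=2m$ and $\dim_\rz\fp=2p$. We call $\xi$ {\em positive} if
$2m>p$. We call it {\em non-degenerate} if there is $e\in\fp$ such that
\[
  \fm\longrightarrow\fp\,,\quad a\longmapsto[a,e]
\]
is injective.\qed
\end{defi}

Fix a twistor element. Define an orthogonal complex structure $J$ on
$\fm\oplus\fp$ by
\[
  J=\tfrac12\ad\xi\ \mbox{ on }\fm\,,\qquad J=-\ad\xi\ \mbox{ on }\fp\,.
\]
The letters $a,b$ will always denote elements of $\fm$, and $x,y$ elements of
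$\fp$.

\begin{lemma}\label{anti}
$[a,Jx]=-J[a,x]=[Ja,x]$.
\end{lemma}
\pf
The eigenvalues of $\ad\xi$ are $\pm2i$ on $\fm_\cz$ and $\pm i$ on
$\fp_\cz$. Since eigenvalues add under brackets, $\ad a$ interchanges the two
eigenspaces in $\fp_\cz$. This is the first equality. The Jacobi identity then
gives
\[
  2[Ja,x]=[\xi,[a,x]]-[a,[\xi,x]]=-J[a,x]+[a,Jx]=-2J[a,x]\,.
\]
\qed

Let $V$ be the centralizer of $\xi$ in $K$. Its Lie algebra is $\fv$, and it
preserves $\fm$, $\fp$, $J$ and the scalar product. Put $\tilde Z=G/V$, so
that $T\tilde Z=G\times_V(\fm\oplus\fp)$. The summand $\fm$ is tangent to the
fibers of the projection $\tilde Z\to\tilde M$. We describe tensors on
$\tilde Z$ by $V$-equivariant functions on $G$. In particular $J$ is a
$G$-invariant almost complex structure on $\tilde Z$.

If $\Gamma\subset G$ is a torsion-free cocompact lattice, then
\[
  Z_\Gamma\ :=\ \Gamma\backslash G/V
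\]
is a closed connected manifold of dimension $2(m+p)$, covered by $\tilde Z$.

\subsection{The symplectic form and the first Chern class}
\begin{prop}\label{monotone}
The formula $\omega(X,Y)=-B(\xi,[X,Y])$, for $X,Y\in\fm\oplus\fp$, defines a
$G$-invariant symplectic form on $\tilde Z$, and $J$ is compatible with it.
On $Z_\Gamma$,
\[
  c_1(Z_\Gamma)\ =\ \frac{2m-p}{2\pi|\xi|^2}\,[\omega]\,.
\]
So if $\xi$ is positive, $Z_\Gamma$ is monotone after rescaling $\omega$.
\end{prop}
\pf
Let $\theta$ be the left invariant Maurer-Cartan form. The pull-back of
$\omega$ to $G$ is the differential of $B(\xi,\theta)$, so $\omega$ is
closed. From $\omega(X,JY)=-B([\xi,X],JY)$ we get
\begin{equation}\label{metric}
  \omega\big(a+x,\,J(b+y)\big)\ =\ 2\langle a,b\rangle+\langle x,y\rangle\,.
\end{equation}
This proves non-degeneracy and compatibility.

The $\fv$-component of $\theta$ is an invariant connection on $G\to\tilde Z$.
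Its curvature is $(X,Y)\mapsto-[X,Y]_\fv$. Hence $c_1$ is represented by
$-\frac{i}{2\pi}\chi([X,Y]_\fv)$, where $\chi$ is the complex trace of the
representation of $\fv$ on $(\fm\oplus\fp,J)$. Both $\chi$ and
$B(\xi,\cdot)$ vanish on $[\fv,\fv]$, and $\chi(\xi)=i(2m-p)$. Therefore
\[
  \chi\ =\ -\frac{i(2m-p)}{|\xi|^2}\,B(\xi,\cdot)\quad\mbox{on }\fv\,.
\]
Since $B(\xi,[X,Y]_\fv)=B(\xi,[X,Y])$, substitution gives the claim.
\qed

\subsection{Examples}
Positivity asks for $\fm$ to be large compared to $\fp$, and non-degeneracy
asks for it to be small. The two conditions can nevertheless be met together.

\begin{prop}\label{examples}
The following groups have positive, non-degenerate twistor elements:
\begin{enumerate}
\item $G={\rm Sp}(2q,q)$ for $q\ge1$, with $m=q(2q+1)$ and $p=4q^2$
\item $G=F_{4(-20)}$, with $m=7$ and $p=8$.
\end{enumerate}
\end{prop}
\pf
1)\ \ Here $\fk=\mathfrak{sp}(2q)\oplus\mathfrak{sp}(q)$, and $\fp$ is the
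space of quaternionic $2q\times q$ matrices. The first summand of $\fk$ acts
on $\fp$ by left multiplication. We have
\[
  \mathfrak{sp}(2q)\ =\ \mathfrak u(2q)\oplus\fm\,,\qquad
  \fm=\{jS\mid S\mbox{ complex symmetric of size }2q\}\,.
\]
Let $\xi=i\cdot{\rm Id}\in\mathfrak u(2q)$. Then $\ad\xi$ is left
multiplication by $i$ on $\fp$ and by $2i$ on $\fm$. It vanishes on
\[
  \fv\ =\ \mathfrak u(2q)\oplus\mathfrak{sp}(q)
  \ =\ \rz\xi\oplus\mathfrak{su}(2q)\oplus\mathfrak{sp}(q)\,.
\]
So $\xi$ is a twistor element with the stated $m$ and $p$, and $2m-p=2q>0$.

Let $e_1$ and $e_2$ consist of the first and the last $q$ columns of the unit
matrix of size $2q$, and put $e=e_1+je_2$. Then
\[
  [jS,e]\ =\ jSe_1-\bar Se_2\,.
\]
This vanishes only if $Se_1=Se_2=0$, that is, if $S=0$.

\noindent
2)\ \ Here $\fk=\mathfrak{spin}(9)$ and $\fp=\rz^{16}$ is the spin
representation \cite{harvey}. So there are anticommuting orthogonal
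involutions $P_0,\dots,P_8$ of $\fp$, and $\fk$ is identified with the span of
the $P_\mu P_\nu$, $\mu<\nu$. For $u\in\rz^7$ write
$P_u=\sum_{\nu=2}^8u_\nu P_\nu$. The element $\xi=P_0P_1$ has square $-1$ on
$\fp$, and
\[
  [\xi,P_0P_u]=-2P_1P_u\,,\qquad[\xi,P_1P_u]=2P_0P_u\,.
\]
Thus $\xi$ is a twistor element, with $\fv=\rz\xi\oplus\mathfrak{spin}(7)$ and
$\fm=\{P_0P_u+P_1P_v\mid u,v\in\rz^7\}$. We have $2m-p=6$.

Take a unit vector $e$ with $P_0e=e$. Then $P_0P_ue$ and $P_1P_ve$ lie in
different eigenspaces of $P_0$, and they have lengths $|u|$ and $|v|$. Their
sum vanishes only if $u=v=0$.
\qed

\begin{rem}\rm
For $G={\rm Sp}(2,1)$ the space $\tilde M$ is the quaternionic hyperbolic
plane. The fiber $K/V={\rm Sp}(2)/{\rm U}(2)$ is the quadric threefold, and
$\dim Z_\Gamma=14$.

The manifolds studied by Evans belong to $G={\rm SO}_0(6,1)$, with $m=p=3$.
This twistor element is positive. It is degenerate, because $a\mapsto[a,e]$
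maps the six-dimensional space $\fm$ into the five-dimensional space
$e^\perp$.\qed
\end{rem}


\section{Exact forms on the covering space}\label{ch_forms}
We now associate exact 2-forms on $\tilde Z$ to functions on $\tilde M$, and
construct the two functions that we need.

\subsection{The form $\Theta$}
Let $\Psi$ be a smooth function on $\tilde M$. An element $g\in G$ identifies
$T_{go}\tilde M$ with $\fp$. In these frames the gradient and the Hessian of
$\Psi$ become functions
\[
  w_\Psi:G\longrightarrow\fp\,,\qquad H_\Psi:G\longrightarrow{\rm End}(\fp)\,,
\]
with $H_\Psi$ symmetric. We abbreviate
\[
  \Delta_\Psi(x)\ :=\ \langle H_\Psi x,x\rangle+\langle H_\Psi Jx,Jx\rangle\,.
\]
Let $\eta$ be the 1-form on $\tilde Z$ given by
$\eta(a+x)=\langle Jw_\Psi,x\rangle$, and put $\Theta_\Psi=d\eta$.

\begin{lemma}\label{theta}
With $w=w_\Psi$ and $H=H_\Psi$,
\[
  \Theta_\Psi(a+x,\,b+y)=\langle JHx,y\rangle-\langle JHy,x\rangle
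  -2\langle J[a,w],y\rangle+2\langle J[b,w],x\rangle\,.
\]
In particular, for $X=a+x$,
\[
  \Theta_\Psi(X,JX)\ =\ \Delta_\Psi(x)\,.
\]
\end{lemma}
\pf
We compute on $G$, with $X=a+x$ and $Y=b+y$ viewed as left invariant vector
fields. We have $w(gk)=\Ad(k^{-1})w(g)$ for $k\in K$, and the frames
$g\exp(tx)$ are parallel along the geodesic $g\exp(tx)o$. Hence
$X(w)=Hx-[a,w]$. The $\fp$-component of $[X,Y]$ is $[a,y]-[b,x]$. So
\[
  d\eta(X,Y)=\langle J(Hx-[a,w]),y\rangle-\langle J(Hy-[b,w]),x\rangle
  -\langle Jw,[a,y]\rangle+\langle Jw,[b,x]\rangle\,.
\]
As $\ad a$ is skew symmetric, Lemma~\ref{anti} gives
\[
  -\langle Jw,[a,y]\rangle=\langle[a,Jw],y\rangle=-\langle J[a,w],y\rangle\,.
\]
The last term is treated in the same way, and the first formula follows.

Now put $b=Ja$ and $y=Jx$. The terms containing $H$ add up to
$\Delta_\Psi(x)$. The other two cancel, because $J[Ja,w]=[a,w]$ by
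Lemma~\ref{anti}.
\qed

\subsection{Two functions on the symmetric space}
The first function is convex and has bounded derivatives.

\begin{lemma}\label{busemann}
There are a smooth function $\rho$ on $\tilde M$ and a constant $c>0$ such
that $|w_\rho|=1$, $H_\rho$ is bounded, and
$\Delta_\rho(x)\ge2c|x|^2$ everywhere on $G$.
\end{lemma}
\pf
Choose a unit vector $e_0\in\fp$ that is regular, so that its centralizer in
$\fp$ is a maximal abelian subspace. Let $\rho$ be the Busemann function of
the ray $\exp(te_0)o$. We use the following standard facts
\cite{eberlein}. The function $\rho$ is smooth and has unit gradient. In every
frame its Hessian is conjugate under $K$ to the non-negative square root of
$(\ad e_0)^2|_\fp$.

So $H_\rho$ varies in a compact set of positive semi-definite operators, each
with abelian kernel. For $x\ne0$ the vectors $x$ and $Jx$ do not commute,
since $-B(\xi,[x,Jx])=|x|^2$ by (\ref{metric}). They therefore cannot both lie
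in the kernel, and $\Delta_\rho(x)>0$. Compactness gives the constant $c$.
\qed

If $G$ has rank one and the metric is scaled to curvature at most $-1$, this
is the familiar fact that the Hessian of a Busemann function has trace at
least $1$ on every 2-plane.

The second function is invariant under a lattice. It is only almost convex,
but its gradient can be prescribed at one point.

\begin{lemma}\label{well}
Let $c,\lambda>0$ and let $e\in\fp$ be a unit vector. There are a
torsion-free cocompact lattice $\Gamma\subset G$ and a smooth
$\Gamma$-invariant function $f$ on $\tilde M$ with
\[
  \Delta_f(x)\ge-c|x|^2\ \mbox{ everywhere on }G\,,\qquad
  w_f(\exp e)=\lambda e\,.
\]
\end{lemma}
\pf
Put $R=3+\lambda/c$. By Borel's theorem $G$ has a cocompact lattice
\cite{borel}. Being finitely generated and linear, this lattice is residually
finite (Malcev) and has a torsion-free subgroup of finite index (Selberg).
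Only finitely many of its elements move $o$ by at most $2R$. So there is a
torsion-free subgroup $\Gamma$ of finite index for which the closed balls of
radius $R$ around the points of $\Gamma o$ are disjoint.

Choose a smooth function $F$ on $[0,\infty)$ that is constant near $0$ and on
$[R-1,\infty)$, with
\[
  F'\ge0\,,\qquad F'(1)=\lambda\,,\qquad F''\ge-c\,.
\]
This is possible because $R-2>\lambda/c$. Let $r$ be the distance to
$\Gamma o$ and put $f=F(r)$. Then $f$ is smooth and $\Gamma$-invariant, and it
is constant outside the balls. Inside a ball $r$ is the distance to the
center, which is convex. Hence
\[
  {\rm Hess}\,f\ =\ F''\,dr^2+F'\,{\rm Hess}\,r\ \ge\ -c\,dr^2\,.
\]
The vectors $x$ and $Jx$ are orthogonal and of equal length, so
$dr(x)^2+dr(Jx)^2\le|x|^2$. This proves the inequality. At $\exp(e)o$ we have
$r=1$, and the gradient of $r$ in the frame $\exp e$ is $e$.
\qed


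\section{Tilting the almost complex structure}\label{ch_tilt}
The goal of this chapter is the following criterion. Positivity of $\xi$
plays no role in it.

\begin{theorem}\label{criterion}
Let $\xi$ be a non-degenerate twistor element of $G$. Then there are a
torsion-free cocompact lattice $\Gamma\subset G$, an $\omega$-compatible
almost complex structure $J'$ on $Z_\Gamma$ and a non-empty open set
$U\subset Z_\Gamma$ that is met by no non-constant $J'$-holomorphic sphere.
\end{theorem}

The proof occupies the next three sections.

\subsection{Choice of data}
Take $\rho$ and $c$ from Lemma~\ref{busemann}. Fix $C>0$ with
$|[a,x]|\le C|a||x|$ for all $a\in\fm$ and $x\in\fp$. By non-degeneracy there
are a unit vector $e\in\fp$ and $\lambda>0$ such that
\[
  \lambda\,|[a,e]|\ >\ 2C|a|\qquad\mbox{for all }a\in\fm\setminus\{0\}\,.
\]
Apply Lemma~\ref{well} to $c$, $\lambda$ and $e$ to obtain $\Gamma$ and $f$.
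We write
\[
  Z=Z_\Gamma\,,\qquad\Theta=\Theta_{\rho+f}\,,\qquad w=w_\rho+w_f\,.
\]
The form $\Theta$ is exact on $\tilde Z$. By Lemma~\ref{theta},
\begin{equation}\label{semipos}
  \Theta(X,JX)\ \ge\ c|x|^2\qquad\mbox{for }X=a+x\,.
\end{equation}
The first two derivatives of $f$ are bounded because $\Gamma$ is cocompact,
and those of $\rho$ are bounded by Lemma~\ref{busemann}. So $\Theta$ is
bounded on $\tilde Z$.

Define an endomorphism $L$ of $T\tilde Z$ by
\[
  L(a+x)\ :=\ [a,w_f]\,.
\]
It involves $f$ but not $\rho$, and so descends to $Z$. By Lemma~\ref{anti} it
anticommutes with $J$. Let $O\subset Z$ be the set of points at which
$|La|>2C|a|$ for all $a\ne0$. This set is open. It contains the image of
$\exp e$, by the choice of $\lambda$. At every point of $\tilde Z$ over $O$ we
have, because $|w_\rho|=1$,
\begin{equation}\label{dominance}
  \langle[a,w],La\rangle\ \ge\ |La|^2-C|a|\,|La|\ \ge\ 2C^2|a|^2\,.
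\end{equation}

Let $L^\dagger$ be the adjoint of $L$ for the metric (\ref{metric}), and put
$Q=L+L^\dagger$. Then $Q$ is symmetric for this metric and anticommutes with
$J$. It follows that $\omega(QX,Y)+\omega(X,QY)=0$. So $e^{tQ}$ preserves
$\omega$ for every $t\in\rz$. Note also that $L^\dagger$ vanishes on $\fm$, so
$Qa=La$.

\subsection{The estimate}
\begin{lemma}\label{estimate}
There is $\eps>0$ with the following property. At every point of $\tilde Z$
over $O$, for all $t\in(0,\eps]$ and all $X\ne0$,
\[
  \Theta\big(e^{tQ}X,\,e^{tQ}JX\big)\ >\ 0\,.
\]
\end{lemma}
\pf
Let $X=a+x$ and $0<t\le1$. Since $\Theta$ and $Q$ are bounded,
\[
  \Theta\big(e^{tQ}X,e^{tQ}JX\big)\ =\ \Theta(X,JX)+t\,D(X)+O(t^2|X|^2)
\]
uniformly on $\tilde Z$. Here $D(X)=\Theta(QX,JX)+\Theta(X,QJX)$ is a
quadratic form with bounded coefficients.

We evaluate $D$ on $\fm$. By Lemmas~\ref{theta} and~\ref{anti},
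\begin{align*}
  \Theta(La,Ja)&=2\langle J[Ja,w],La\rangle=2\langle[a,w],La\rangle\,,\\
  \Theta(a,LJa)&=-2\langle J[a,w],-JLa\rangle=2\langle[a,w],La\rangle\,.
\end{align*}
So $D(a)\ge8C^2|a|^2$ over $O$, by (\ref{dominance}). Together with
(\ref{semipos}) we obtain, with a constant $C_1$ independent of the point,
\[
  \Theta\big(e^{tQ}X,e^{tQ}JX\big)\ \ge\ c|x|^2+8C^2t|a|^2
  -C_1t|x|\big(|a|+|x|\big)-C_1t^2\big(|a|^2+|x|^2\big)\,.
\]
Now use
$C_1t|x||a|\le\frac c2|x|^2+\frac{C_1^2}{2c}t^2|a|^2$. For all sufficiently
small $t$ the right-hand side is then at least $\frac c4|x|^2+4C^2t|a|^2$.
\qed

\subsection{Holomorphic spheres}
\noindent{\em Proof of Theorem~\ref{criterion}.}
Choose a smooth function $\ph:Z\to[0,\eps]$ that has support in $O$ and is not
identically zero. Put
\[
  J'\ :=\ e^{\ph Q}\,J\,e^{-\ph Q}\,,\qquad U\ :=\ \{\ph>0\}\,.
\]
As $e^{\ph Q}$ preserves $\omega$, the structure $J'$ is $\omega$-compatible.
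We pull it back to $\tilde Z$. A tangent vector $X'=e^{\ph Q}X$ satisfies
$J'X'=e^{\ph Q}JX$. So (\ref{semipos}) and Lemma~\ref{estimate} show that
\[
  \Theta(X',J'X')\ \ge\ 0
\]
everywhere, with strict inequality for $X'\ne0$ over $U$.

Let $u:S^2\to Z$ be $J'$-holomorphic. It lifts to a map $\tilde u$ into
$\tilde Z$. In a local holomorphic coordinate $s_1+is_2$,
\[
  \tilde u^*\Theta\ =\ \Theta\big(\partial_1\tilde u,\,
  J'\partial_1\tilde u\big)\,ds_1\wedge ds_2\ \ge\ 0\,.
\]
The integral of this form over $S^2$ is zero, since $\Theta$ is exact. Hence
$\tilde u^*\Theta=0$, and so $du=0$ on the open set $u^{-1}(U)$. If $u$ takes
a value $z\in U$, then $u^{-1}(z)$ is therefore both open and closed. In this
case $u$ is constant.
\qed

\begin{rem}\rm
No derivative of $\ph$ occurs in the argument, because $\Theta$ was defined
using $J$ and not $J'$. This is why the tilt can be cut off freely, and why one
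structure $J'$ serves for all degrees. One may take $J'$ arbitrarily
$C^\infty$-close to $J$, although the $J$-holomorphic spheres cover $Z$.\qed
\end{rem}


\section{Gromov-Witten invariants}\label{ch_gw}
We use only the following properties of GW-invariants \cite{siebert}. For any
tame almost complex structure they are obtained by evaluating cohomology
classes on a rational homology class of the compact space of stable maps.
They do not depend on the almost complex structure. If the space of stable
maps is regular, then this homology class is its fundamental class.

\subsection{Vanishing of invariants with a point insertion}
\label{sect_vanishing}
\noindent{\em Proof of Theorem~\ref{main}.}
Apply Theorem~\ref{criterion} to the twistor elements of
Proposition~\ref{examples}. The groups ${\rm Sp}(2,1)$, $F_{4(-20)}$ and
${\rm Sp}(4,2)$ yield data $(Z,\omega,J',U)$ of dimension $2n$ with $n=7$,
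$15$ and $26$. By Proposition~\ref{monotone} we can rescale $\omega$ so that
$c_1(Z)=[\omega]$. This proves the first assertion.

Let $\mathcal M$ be the space of stable genus zero $J'$-holomorphic maps in a
class $\beta\ne0$, with at least one marked point. The image of such a map is
a union of non-constant spheres. So the evaluation map
$\ev_1:\mathcal M\to Z$ takes values in $Z\setminus U$. The Poincar\'e dual of
a point restricts to zero on $Z\setminus U$. Its pull-back to $\mathcal M$
therefore vanishes, and so does every invariant containing it as a factor.

Given two sets of data $(Z_i,\omega_i,J_i',U_i)$, their product is again
monotone. A non-constant sphere in $Z_1\times Z_2$ has a non-constant
projection to one of the factors, so it misses $U_1\times U_2$. We thus get
examples for every $n$ in the semigroup generated by $7$, $15$ and $26$. The
numbers
\[
  7,\quad15,\quad30,\quad45,\quad60,\quad26,\quad41
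\]
lie in this semigroup and represent all residues modulo $7$. Hence it
contains every $n\ge54$.

Finally, the data pull back to finite covers. By residual finiteness of the
lattices there are connected covers of arbitrarily large degree. The positive
number $c_1^n$ is multiplied by the degree, so these covers represent
infinitely many deformation types.
\qed

\subsection{Curves of positive Chern number in aspherical manifolds}
\label{sect_aspherical}
The second construction uses the flat plane bundles that are extremal in
Milnor's inequality \cite{milnor}. The underlying smooth manifolds are Kuga's
families of abelian varieties over a Shimura curve, but we reverse the sign
of the symplectic form on the fibers.
\vspace{1ex}

\noindent{\em Proof of Theorem~\ref{second}.}
Let $\mathcal O$ be an order in an indefinite quaternion division algebra over
$\qz$. It is a lattice in the real $2\times2$ matrices, and its elements of
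norm one form a cocompact lattice in ${\rm SL}_2(\rz)$ \cite{katok}. Let
$\Gamma$ be a torsion-free subgroup of finite index in this lattice. With
$\mathcal H$ the upper half plane, $\Sigma=\Gamma\backslash\mathcal H$ is a
closed Riemann surface of genus $g\ge2$.

Under left multiplication the $2\times2$ matrices are the sum of two standard
representations $\rz^2$. So for even $k$ the representation $E=(\rz^2)^k$
contains the $\Gamma$-invariant lattice $\Lambda=\mathcal O^{k/2}$. Put
\[
  Y\ :=\ \Gamma\backslash(\mathcal H\times E/\Lambda)\,,\qquad
  \pi:Y\longrightarrow\Sigma\,.
\]
This is a closed manifold with contractible universal cover.

The flat bundle over $\Sigma$ with fiber $\rz^2$ is associated to the standard
character of ${\rm SO}(2)$. Up to orientation, $T\Sigma$ is associated to the
square of this character. So the flat bundle has Euler number $\pm(g-1)$.
Choose the sign of the area form on $\rz^2$ so that the Euler number is $g-1$.
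Let $\Omega$ be the sum of these forms on $E$. It defines a closed 2-form on
$Y$. Put $\omega=\Omega+\pi^*\sigma$, where $\sigma$ is an area form on
$\Sigma$.

Let $\mathcal E\to\Sigma$ be the flat bundle with fiber $E$, and choose an
$\Omega$-compatible complex structure $I$ on it. Then $\deg\mathcal E=k(g-1)$.
Define $J$ on $Y$ by $I$ along the fibers, and by the complex structure $j$ of
$\Sigma$ along the flat horizontal distribution. It is compatible with
$\omega$, and $TY=\pi^*(T\Sigma\oplus\mathcal E)$. Hence $c_1(Y)$ is
$(k-2)(g-1)$ times the Poincar\'e dual of a fiber. For $k\ge4$ this shows
$c_1(Y)\cdot[\omega]^k>0$. For the class $\beta$ of the zero section it shows
$c_1(Y)\cdot\beta>0$.

Consider a stable $J$-holomorphic map of genus $g$ in the class $\beta$,
without marked points. The form $\Omega$ is non-negative on $J$-complex lines,
and vanishes only on the horizontal ones. Since $\Omega\cdot\beta=0$, the map
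is horizontal. It has degree one over $\Sigma$. So exactly one component is
non-constant, and $\pi$ maps it isomorphically to $\Sigma$. This component
accounts for the whole genus, so by stability there is no other.

Thus the stable maps are the flat sections of $Y$ in the class $\beta$. Flat
sections correspond to points of $(E/\Lambda)^\Gamma$, which is a finite group
because $E^\Gamma=0$. Translation by this group preserves $\omega$ and $J$. So
it remains to show that the zero section is regular and isolated: all the
stable maps then count with the same sign.

The linearized equation at the zero section is the direct sum of two parts.
The part along $\Sigma$, including deformations of the domain, is the
linearized equation for the identity map of $\Sigma$. It is an isomorphism.
The normal part is the operator
\[
  s\ \longmapsto\ \nabla s+I\circ\nabla s\circ j
\]
on sections of $\mathcal E$, with $\nabla$ the flat connection. Its index is
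$2\big(k(1-g)+\deg\mathcal E\big)=0$. If $s$ lies in the kernel, then
$s^*\Omega$ is a positive multiple of $|\nabla s|^2\sigma$. But $s$ is
homotopic to the zero section, so $\int_\Sigma s^*\Omega=0$. Hence $s$ is flat,
and $s=0$. The normal part is thus an isomorphism too. The genus $g$ invariant
of $\beta$ is therefore a non-zero integer.
\qed


\end{document}
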